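\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Ut}{\widetilde{\mathrm{U}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\kg}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\rg}{\mathfrak{r}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\Lg}{\mathfrak{L}}
\newcommand{\Mg}{\mathfrak{M}}
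\newcommand{\Zg}{\mathfrak{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{\Large\bf Sugawara operators and primitive ideals\\ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the primitive ideals of the completed enveloping algebra of an
untwisted affine Kac--Moody algebra at the critical level. Every such ideal is
generated by its intersection with the Feigin--Frenkel center, and all
quotients by central characters are topologically simple. The primitive ideals
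are thus in bijection with the opers on the punctured disc for the Langlands
dual Lie algebra, with no restriction on the singularity. The main step is to
show that every proper closed ideal annihilates a module which contains,
up to spectral flow, a Whittaker vector for a Takiff algebra.
\end{abstract}

\section{Introduction}
\label{sec:int}

Let $\g$ be a simple finite-dimensional Lie algebra over $\CC$ and let
$\widehat\g$ be the corresponding affine Kac--Moody algebra. A
$\widehat\g$-module is {\em smooth} if each of its vectors is annihilated by
$t^{\ell+1}\g[[t]]$ for some $\ell$. Such a module is a union of modules over
the {\em Takiff algebras} $\g_\ell=\g[t]/t^{\ell+1}\g[t]$. Smooth modules at
the critical level are acted on by a completion $\Ut$ of the enveloping
algebra. Feigin and Frenkel~\cite{ff} proved that the center of $\Ut$ is
topologically generated by the Sugawara operators, and identified it with the
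algebra of functions on the space of opers on the punctured disc for the
Langlands dual Lie algebra; see also \cite{f}. The Casimir elements for
$\g_\ell$, whose symbols were found by Ra\"{\i}s and Tauvel~\cite{rt} and which
were written down for all $\g$ by Molev~\cite{m}, arise from the highest
Sugawara operators that act nontrivially on the module induced from
$\U(\g_\ell)$.

In an irreducible module the central elements take scalar values, and one wants
to know which other relations can hold there. For $\U(\g)$ this is the
classification of primitive ideals initiated by Duflo~\cite{d}. A regular
integral central character carries several primitive ideals, and only the
smallest of them is generated by central elements. For the uncompleted
enveloping algebra of $\widehat\g$, Biswal and Sierra~\cite{bs} showed that the
quotient at any nonzero level is simple; a Virasoro counterpart was recently
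obtained by Pham and Tan~\cite{pt}. The relations which hold in smooth modules,
such as those given by the Sugawara operators or by integrability, are
therefore visible only after completion.

We prove that at the critical level {\em the Sugawara operators account for all
relations}. Namely, if the center acts on a nonzero smooth module by the
character attached to an oper $\chi$, then the annihilator of the module in
$\Ut$ is the closed ideal generated by the kernel of this character
(Theorem~\ref{thm:main}). Hence the primitive ideals of $\Ut$ are parameterized
by opers, and two irreducible smooth modules have the same annihilator exactly
when they have the same oper. This holds for all $\g$ and all opers, including
those with ramified irregular singularities.

The closest earlier results known to us concern opers without singularity, or
highest weight modules. Frenkel and Gaitsgory~\cite{fg} proved that the central
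quotients of the vacuum module are irreducible, and Arakawa~\cite{a} studied
the Drinfeld--Sokolov reduction of irreducible highest weight modules at the
critical level. Raskin and Yang~\cite{ry} proved the localization theorem for
opers without singularity, by an argument which also involves Whittaker
objects and Moy--Prasad filtrations.

Our proof shows that each proper closed ideal annihilates a module with a
Whittaker vector (Theorem~\ref{thm:whit}). Starting from an arbitrary vector,
we lower its depth step by step, passing to smaller twisted Levi subalgebras,
until depth zero is reached. There the critical value of the level allows us to
move a highest weight through the alcoves until it becomes antidominant. This
produces a Whittaker vector for the Levi subalgebra, which is then carried back
to $\widehat\g$. Finally, the theorem of Musta\c{t}\u{a}, Eisenbud and
Frenkel~\cite{mu} on the nilpotent cones of Takiff algebras shows that Whittaker
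vectors detect all ideals of a central quotient.

Several of these techniques are borrowed from $p$-adic groups. The descent
follows Moy and Prasad~\cite{mp}, and the subalgebras in
Section~\ref{sec:types} are modelled on the construction of Yu~\cite{yu} and
the exhaustion theorems of Kim~\cite{kim} and Fintzen~\cite{fi}. Raising the
depth of a Whittaker vector goes back to Rodier~\cite{ro}, and was adapted to
loop groups by Raskin~\cite{ra}.

\section{Gradings and characters}
\label{sec:gr}

Let $\langle\,,\rangle$ be the Killing form on $\g$. Set $\G=\g((t))$ and
$X[r]=Xt^r$. We denote by $\U$ the enveloping algebra of the central extension
of $\G$ at the critical level, so that
\begin{equation}\label{rel}
X[r]\,Y[s]-Y[s]\,X[r]=[X,Y][r+s]-\frac r2\,\delta_{r,-s}\langle X,Y\rangle
\end{equation}
in $\U$. The completed algebra is $\Ut=\varprojlim\U/\U\,t^N\g[[t]]$. The
annihilator of a smooth module is a closed two-sided ideal of $\Ut$, and it is
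called {\em primitive} if the module is irreducible. For $a,b\in\G$ the symbol
$[a,b]$ will mean the bracket in $\G$, and $(a,b)$ the constant term of
$\langle a,b\rangle\in\CC((t))$.

Fix a Cartan subalgebra $\h\subset\g$, with the coroot lattice $Q^\vee$ and its
real span $\h_\RR$. Each $x\in\h_\RR$ defines a grading of $\G$: if $X$ has
weight $\al$, then $X[r]$ has {\em $x$-degree} $r+\al(x)$. For a graded
subspace $\mathfrak E\subset\G$ we write $\mathfrak E_{x,j}$ for the component
of degree $j$, and $\mathfrak E_{x,\ge j}$, $\mathfrak E_{x,>j}$ for the closed
spans of the indicated components. Evaluation at $t=1$ identifies $\G_{x,j}$
with the eigenspace of
\[
\theta_x=\exp(2\pi\ii\ad x)
\]
in $\g$ for the eigenvalue $e^{2\pi\ii j}$. We use the same letter for a
homogeneous element and for its value, and call the element semisimple or
nilpotent if its value is. It follows from \eqref{rel} that
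\begin{equation}\label{split}
ab-ba=[a,b]+\tfrac12\,(x,[a,b]),\qquad a,b\in\G_{x,\ge0}.
\end{equation}
In particular, $\G_{x,>0}$ is a Lie subalgebra of $\U$.

For $N>0$ the quotient $\U/\U\,\G_{x,\ge N}$ is graded. In each term of its
Poincar\'e--Birkhoff--Witt filtration the degrees are bounded above and the
homogeneous components are finite-dimensional. So the adjoint action of
$\G_{x,\ge0}$ on this quotient is locally finite, and $\ad b$ is locally
nilpotent if $b\in\G_{x,>0}$ or if $b$ is a nilpotent element of $\G_{x,0}$.
For such $b$ the automorphism $\exp\ad b$ of $\Ut$ preserves every closed
two-sided ideal. Products of these automorphisms will be called
{\em conjugations}.

A coweight $\mu$ defines the {\em spectral flow} automorphism $\tau_\mu$ of
$\Ut$. It takes $X[r]$ to $X[r+\al(\mu)]$ for a root vector $X$ of weight $\al$,
and $H[r]$ to $H[r]-\frac12\delta_{r,0}\langle\mu,H\rangle$ for $H\in\h$. It
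maps $\G_{x,j}$ onto $\G_{x-\mu,j}$ for $j\ne0$. If $\mu\in Q^\vee$, then
$\tau_\mu$ is a conjugation, because $t^\mu$ is a product of elements of root
subgroups.

Until the end of Section~\ref{sec:whit} we fix a proper closed two-sided ideal
$I\subset\Ut$. An {\em $I$-module} is a smooth module annihilated by $I$.

\begin{defin}\label{def:occ}
Let $\vp$ be a continuous character of an open subalgebra
$\kg\subset\G_{x,>0}$. The pair $(\kg,\vp)$ {\em occurs} if some $I$-module
contains a nonzero vector on which $\kg$ acts by $\vp$.
\end{defin}

Equivalently, the largest quotient $B(\kg,\vp)$ of
$\U\ot_{\U(\kg)}\CC_\vp$ annihilated by $I$ is nonzero. This quotient has at
most countable dimension. Any $a\in\G_{x,\ge0}$ with
$[a,\kg]\subset\ker\vp$ acts on it by right multiplication, and the difference
of the left and right multiplications is $\ad a$. Occurrence is preserved by
conjugations and by restriction to smaller open subalgebras. Since $I$ is
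proper and closed, the pair $(t^N\g[[t]],0)$ occurs for large $N$.

\begin{lem}\label{lem:count}
Let $Y$ be a nonzero vector space of at most countable dimension.

\noindent
{\rm(i)} For any operator $R$ on $Y$, some $R-c$ with $c\in\CC$ is not
invertible.

\noindent
{\rm(ii)} Let $R_1,\dots,R_k$ be commuting operators on $Y$. Suppose that for
any $c_1,\dots,c_k\in\CC$ there is an automorphism of $Y$ which conjugates each
$R_i$ to $R_i+c_i$. Then $Y\ne R_1Y+\dots+R_kY$.
\end{lem}

\begin{proof}
If (i) failed, $Y$ would be a vector space over the field of rational functions
in $R$, which has uncountable dimension. In (ii) the set of eigenvalues of $R_1$
is at most countable and invariant under translations, hence empty. By (i) some
$R_1-c$ is not surjective, and so neither is $R_1$. Now apply induction to
$Y/R_1Y$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $\kg\subset\kg'$ be open subalgebras of $\G_{x,>0}$ with
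$[\kg',\kg']\subset\kg$, and let $\vp$ be a continuous character of $\kg'$ such
that $(\kg,\vp)$ occurs.

\noindent
{\rm(i)} A pair $(\kg',\vp')$ occurs for some $\vp'$ which agrees with $\vp$ on
$\kg$.

\noindent
{\rm(ii)} Suppose that a subspace $\bg\subset\G_{x,>0}$ satisfies
$[\bg,\kg']\subset\kg$ and $\vp([\bg,\kg])=0$, and that the functionals
$\vp([b,\,\cdot\,])$ with $b\in\bg$ exhaust $(\kg'/\kg)^*$. Then $(\kg',\vp)$
occurs.
\end{lem}

\begin{proof}
For (i) we may assume that $\kg'=\kg\oplus\CC a$. Let $R$ be the right
multiplication by $a$ on $B(\kg,\vp)$. By Lemma~\ref{lem:count}(i), the kernel
or the cokernel of some $R-c$ is a nonzero $I$-module. Set $\vp'(a)=c$. On this
module each $b\in\kg'$ acts as $\ad b+\vp'(b)$, and Engel's theorem provides a
nonzero vector annihilated by $\ad\kg'$. In (ii) the automorphism $\exp\ad b$
preserves $\kg'$ and changes $\vp'$ by $\vp([b,\,\cdot\,])$. So $\vp'$ is
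conjugate to $\vp$.
\end{proof}

\section{Types of positive depth}
\label{sec:types}

Consider real numbers $r_1>\dots>r_d>0$, where $d\ge0$, and nonzero commuting
semisimple elements $\psi_1,\dots,\psi_d\in\g[t,t^{-1}]$ such that the affine
space
\[
\Ac=\{x\in\h_\RR\mid\psi_i\in\G_{x,-r_i}\ \text{for all}\ i\}
\]
is nonempty. We put $r_0=\infty$. Let $\Lg^i$ be the centralizer of
$\psi_1,\dots,\psi_i$ in $\G$, so that $\Lg^0=\G$, and let
$\Mg^i=[\psi_i,\Lg^{i-1}]$. Then $\Lg^{i-1}=\Lg^i\oplus\Mg^i$ is an orthogonal
decomposition, graded for every $x\in\Ac$.

\begin{defin}
These data form a {\em chain} if for each $i$ and $x\in\Ac$ the subspace
$\h\cap\Lg^i$ is a Cartan subalgebra of the reductive Lie algebra
$\Lg^i_{x,0}$.
\end{defin}

For a chain we set
\[
\ga=\psi_1+\dots+\psi_d,\qquad\Lg=\Lg^d,\qquad\ag=\h\cap\Lg,\qquad
\ag_\RR=\ag\cap\h_\RR,
\]
and denote by $\lf\subset\g$ the Levi subalgebra obtained by evaluating $\Lg$ at
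$t=1$. The subspace $\ag$ is the common kernel of some roots, and $\Ac$ is a
translate of $\ag_\RR$. The centralizer of $\ag$ in $\Lg_{x,0}$ does not depend
on $x\in\Ac$. Hence it is enough to check the condition in the definition at one
point, and removing $\psi_d$ from a chain gives a chain.

The numbers $r_i$ are rational with bounded denominators. Indeed, some basic
invariant polynomial of $\g$ does not vanish at $\psi_i$. If its degree is $k$,
then the relation $\theta_x\psi_i=e^{-2\pi\ii r_i}\psi_i$ gives $kr_i\in\ZZ$.

For $x\in\Ac$ and a finite number $s$ with $0<s\le r_d$, introduce the subspaces
\[
\m_x=\bigoplus_{i=1}^d\Mg^i_{x,>r_i/2},\qquad
V_x=\bigoplus_{i=1}^d\Mg^i_{x,r_i/2},\qquad
\kg_{x,s}=\Lg_{x,\ge s}\oplus\m_x.
\]

\begin{lem}\label{lem:br}
Let $\eta\in\Lg_{x,-s}$ and $\vp=(\ga+\eta,\,\cdot\,)$. Then
\[
[\kg_{x,s}+V_x,\kg_{x,s}]\subset(\Lg_{x,>s}\oplus\m_x)\cap\ker\vp
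\qquad\text{and}\qquad[V_x,V_x]\subset\kg_{x,s}.
\]
The form $\vp([\,\cdot\,,\cdot\,])$ on $V_x$ is nondegenerate if $s<r_d$ or if
$\eta$ is nilpotent.
\end{lem}

\begin{proof}
The functional $\vp$ vanishes on each $\Mg^i$, and $[\Lg^i,\Mg^i]\subset\Mg^i$.
This deals with all brackets except those of two elements of $\Lg$ and those of
two elements of the same $\Mg^i$. The former have degree $>s$ and are orthogonal
to $\ga$, which is central in $\Lg$. The latter lie in $[\Lg^{i-1},\Lg^{i-1}]$,
so they are orthogonal to $\psi_j$ for $j<i$. Their degree is at least $r_i$,
and exceeds $r_i$ unless both elements lie in $V_x$. A bracket of degree $>r_i$
is orthogonal to $\eta$ and to $\psi_j$ for $j\ge i$. This proves the
inclusions. On $\Mg^i_{x,r_i/2}$ the form is defined by $\psi_i$, or by
$\psi_d+\eta$ if $r_i=s$. Under our assumptions this element acts invertibly on
$\Mg^i$.
\end{proof}

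We will call $(x,s,\eta)$ a {\em type} of depth $s$, and say that it occurs if
$(\kg_{x,s},\vp)$ does. Conjugation by exponentials of nilpotent elements of
$\Lg_{x,0}$ fixes the chain and $\kg_{x,s}$, and acts on $\eta$ in the natural
way.

A vector of $\ag$-weight $\al$ and $x$-degree $j$ has $y$-degree $j+\al(y-x)$
for $y\in\Ac$. We say that $(y,s')$ is {\em close} to $(x,s)$ if all strict
inequalities between the degrees of weight vectors and the numbers
$0,\pm s,r_i/2$ persist when $(x,s)$ is replaced by $(y,s')$. This holds in a
neighborhood of $(x,s)$. In that case
\begin{equation}\label{close}
\Lg_{x,>s}\subset\Lg_{y,\ge s'}\subset\Lg_{x,\ge s}
\qquad\text{and}\qquad\m_y=\m_x\oplus V^+_x,
\end{equation}
where $V_x^+\subset V_x$ is the sum of the weight spaces with $\al(y-x)>0$.

\begin{prop}\label{prop:move}
Let $(y,s')$ be close to $(x,s)$, with $0<s,s'\le r_d$.

\noindent
{\rm(i)} Suppose that $(x,s,\eta)$ occurs, that $\eta\in\Lg_{y,\ge-s'}$, and
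that $\eta$ is nilpotent if $s=r_d$. Then $(y,s',\eta')$ occurs, where $\eta'$
is the component of $\eta$ of $y$-degree $-s'$.

\noindent
{\rm(ii)} If $(y,s',\eta)$ occurs, then $(x,s,\eta+\zeta)$ occurs for some
$\zeta\in\Lg_{x,-s}\cap\Lg_{y,>-s'}$.
\end{prop}

\begin{proof}
(i) The subspace $V_x^+$ is isotropic for the form of Lemma~\ref{lem:br}.
Indeed, $\ga$ has weight zero, and $\eta$ contributes to the form only if
$s=r_d$. In that case its weights satisfy $\al(y-x)\ge s-s'\ge0$. By
Lemmas~\ref{lem:ext}(ii) and~\ref{lem:br}, applied with $\bg=V_x$, the pair
$(\kg_{x,s}\oplus V^+_x,\vp)$ occurs. It remains to restrict to $\kg_{y,s'}$,
using \eqref{close}.

(ii) By closeness, $\eta\in\Lg_{x,-s}$. Restrict to
$\kg=\Lg_{y,\ge s'}\oplus\m_x$ and apply Lemma~\ref{lem:ext}(i) with
$\kg'=\kg_{x,s}$. The functionals on $\kg'/\kg$ are given by the elements
$\zeta$ in the statement.
\end{proof}

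\begin{cor}\label{cor:lower}
If a type $(x,s,\nu)$ with nilpotent $\nu$ occurs, then a type $(y,s',0)$ with
$s'<s$ occurs.
\end{cor}

\begin{proof}
By the graded Jacobson--Morozov theorem \cite{v}, there is a semisimple element
$h\in\Lg_{x,0}$ with integer eigenvalues such that $[h,\nu]=2\nu$. After a
conjugation $h\in\ag_\RR$. Apply Proposition~\ref{prop:move}(i) with
$y=x+\ve h$ and $s'=s-\ve$ for a small $\ve>0$.
\end{proof}

\begin{lem}\label{lem:levi}
Suppose that $(x,s,\eta)$ occurs with $s<r_d$, and that the Jordan decomposition
$\eta=\psi+\nu$ has nonzero semisimple part $\psi$. Then, after a conjugation,
$\psi_{d+1}=\psi$ and $r_{d+1}=s$ extend the chain, and the type $(x,s,\nu)$
occurs for the extended chain.
\end{lem}

\begin{proof}
Both $\psi$ and $\nu$ belong to $\Lg_{x,-s}$. Conjugate so that $\ag$ contains a
Cartan subalgebra of the centralizer of $\psi$ in $\Lg_{x,0}$. We then have an
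extended chain; write $\Mg=\Mg^{d+1}$. The subalgebra attached to the new type
is $\kg_{x,s}+\Mg_{x,>s/2}$, and its character is given by the same functional
$\vp=(\ga+\eta,\,\cdot\,)$.

We add the components $\Mg_{x,j}$ with $s>j>s/2$ one at a time, in decreasing
order of $j$. To do so, apply Lemma~\ref{lem:ext}(ii) to
\[
\kg=\kg_{x,s}+\Mg_{x,>j},\qquad\kg'=\kg_{x,s}+\Mg_{x,\ge j},\qquad
\bg=\Mg_{x,s-j}.
\]
The brackets $[\kg',\kg']$ and $[\bg,\kg']$ lie in $\kg_{x,s}$. The brackets
$[\bg,\kg]$ lie in $[\Lg,\Lg]_{x,>s}+\m_x$, where $\vp$ vanishes. The pairing of
$\bg$ with $\Mg_{x,j}$ is nondegenerate because $\ad\eta$ is invertible on
$\Mg$.
\end{proof}

For $x\in\Ac$ set $\kg_x=\Lg_{x,>0}\oplus\m_x$. This is $\kg_{x,s}$ for small
$s>0$. We also write $\ga$ for its character $(\ga,\,\cdot\,)$.

\begin{prop}\label{prop:desc}
There exist a chain and a point $x\in\Ac$ such that $(\kg_x,\ga)$ occurs.
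\end{prop}

\begin{proof}
Consider a chain for which some type $(y,s',0)$ with $s'<r_d$ occurs. The chain
with $d=0$ has this property. Let $s$ be the infimum of all such $s'$. The
conjugations $\tau_\mu$ with $\mu\in Q^\vee\cap\ag$ fix the chain and translate
$y$ by a lattice of full rank in $\ag_\RR$. So there are occurring types
$(y,s',0)$ such that the pairs $(y,s')$ converge to a point $(x,s)$.

If $s=0$, then $\kg_x\subset\kg_{y,s'}$ for close $(y,s')$ and we are done. If
$s>0$, then some type $(x,s,\eta)$ occurs by Proposition~\ref{prop:move}(ii).
The element $\eta$ is not nilpotent, by Corollary~\ref{cor:lower} and the choice
of $s$. Lemma~\ref{lem:levi} now gives a longer chain, and by
Corollary~\ref{cor:lower} it has the property we started with. The process
stops, because the decreasing positive numbers $r_i$ have bounded denominators.
\end{proof}

\section{Types of depth zero}
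\label{sec:zero}

We first recall two facts about a reductive Lie algebra $\rg$ with a Cartan
subalgebra $\ag$ and a maximal nilpotent subalgebra $\n$ normalized by $\ag$.
For a finite-dimensional $\ag$-module $E$, let $\delta(E)\in\ag^*$ be half the
sum of its weights. Denote by $M(\la)$ the Verma module with highest weight
$\la-\delta(\n)$, and by $Z_\la$ the kernel of its central character. The ideal
$Z_\la$ does not depend on $\n$. The weight $\la$ is {\em dominant} if
$\la(\al^\vee)$ is not a negative integer for any root $\al$ of $\n$, and
{\em antidominant} if $-\la$ is dominant. A {\em Harish-Chandra bimodule} is a
$\U(\rg)$-bimodule on which the adjoint action of $\rg$ is locally finite and
semisimple. We do not assume that it is finitely generated.

\begin{lem}\label{lem:hc}
Let $X$ be a Harish-Chandra bimodule.

\noindent
{\rm(i)} If $\la$ is dominant and $X\ne XZ_\la$, then
$X\ot_{\U(\rg)}M(\la)\ne0$.

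\noindent
{\rm(ii)} If $\la$ is antidominant and $X\ot_{\U(\rg)}M(\la)\ne0$, then
$X\ot_{\U(\n')}\CC_\vartheta\ne0$ for any nondegenerate character $\vartheta$ of
any maximal nilpotent subalgebra $\n'$.
\end{lem}

\begin{proof}
Replace $X$ by $X/XZ_\la$ and write it as the union of its finitely generated
sub-bimodules $X'$.

(i) On finitely generated Harish-Chandra bimodules annihilated by $Z_\la$ on the
right, the functor $X'\mapsto X'\ot M(\la)$ is faithful and takes values in
finitely generated modules \cite[Theorem~5.9]{bg}. If $X\ot M(\la)=0$, then for
each $X'$ the functor takes some inclusion $X'\subset X''$ to zero. Hence
$X'=0$.

(ii) The module $M(\la)$ is irreducible and its annihilator is generated by
$Z_\la$; see \cite[7.6.24 and 8.4.3]{dix}. Choose $X'$ with
$X'\ot M(\la)\ne0$. Any larger ideal $J$ satisfies $JM(\la)=M(\la)$, so the
right annihilator of $X'$ is generated by $Z_\la$. Thus the associated variety
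of $X'$ is the whole nilpotent cone. The functor
$-\ot_{\U(\n')}\CC_\vartheta$ is exact on finitely generated Harish-Chandra
bimodules, and it does not vanish on those whose associated variety contains a
regular nilpotent element \cite[Sec.~4]{gi}. So $X'\ot\CC_\vartheta$ is nonzero
and embeds into $X\ot\CC_\vartheta$.
\end{proof}

Now fix a chain provided by Proposition~\ref{prop:desc}. For $z\in\Ac$ set
$\rg=\Lg_{z,0}$ and $B_z=B(\kg_z,\ga)$. The subspace $\rg\oplus V_z$ normalizes
$\kg_z$ and its character $\ga$. Let $\Hc_z$ be the quotient of the subalgebra
of $\U$ generated by $\rg\oplus V_z\oplus\kg_z$ by the relations $a=\ga(a)$ for
$a\in\kg_z$. This algebra acts on $B_z$ from the right. By Lemma~\ref{lem:br},
the space $V_z$ generates a Weyl algebra in $\Hc_z$. For $a\in\rg$ let $q(a)$ be
the symmetrized quadratic element of this Weyl algebra whose commutator with any
$b\in V_z$ equals $[a,b]$.

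Define the function $\sigma$ on $\RR/\ZZ$ by $\sigma(0)=0$ and
$\sigma(j)=j-\frac12$ for $0<j<1$. The Lie algebra $\g$ is the direct sum of
$\lf$ and of the images of the $\Mg^i$ under evaluation at $t=1$. Let $E_z$ be
the operator on $\g$ which acts on the $e^{2\pi\ii j}$-eigenspace of $\theta_z$
by $\sigma(j)$ within $\lf$, and by $\sigma(j-r_i/2)$ within the image of
$\Mg^i$. It commutes with $\ad\rg$, so that
\[
\epsilon_z(a)=-\tfrac12\tr_\g(E_z\ad a)
\]
is a character of $\rg$. By \eqref{split}, the map
\begin{equation}\label{sharp}
a\mapsto a^z=a+\tfrac12\,(z,a)+\epsilon_z(a)-q(a)
\end{equation}
is an $\rg$-equivariant Lie algebra homomorphism $\rg\to\Hc_z$, whose image
commutes with $V_z$. We regard $B_z$ as a right $\U(\rg)$-module via
\eqref{sharp}. Together with the adjoint action of $\rg$, this makes it a
Harish-Chandra bimodule. The same holds for any subquotient of the
$(\Ut,\Hc_z)$-bimodule $B_z$.

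Let $y\in\Ac$ be close to $z$. Denote by $\n$ and $V_z^+$ the sums of the weight
spaces of $\rg$ and $V_z$, respectively, with $\al(y-z)>0$. Then
\[
\kg_y=\kg_z\oplus\n\oplus V_z^+ .
\]
For small $\ve$ the difference $\sigma(j+\ve)-\sigma(j)$ equals $\ve$ if
$j\notin\ZZ$, and equals $\ve-\frac12\operatorname{sgn}\ve$ if $j\in\ZZ$. The
second case corresponds to the weight vectors of $\rg\oplus V_z$, whose weights
come in opposite pairs. Since $\tr_\g\big(\ad(y-z)\ad h\big)=(y-z,h)$, we obtain
\begin{equation}\label{crit}
\tfrac12\,(y,h)+\epsilon_y(h)=\tfrac12\,(z,h)+\epsilon_z(h)
+\delta(\n\oplus V_z^+)(h),\qquad h\in\ag.
\end{equation}

Call a point $y\in\Ac$ {\em generic} if $\ag$ acts trivially on
$\Lg_{y,0}\oplus V_y$. Then $\Lg_{y,0}=\ag$ and
$h^y=h+\frac12(y,h)+\epsilon_y(h)$ for $h\in\ag$. We say that a weight
$\la\in\ag^*$ {\em occurs at} $y$ if some $I$-module has a nonzero vector on
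which $\kg_y$ acts by $\ga$ and each $h^y$ acts by $\la(h)$. By \eqref{crit},
this condition is locally constant on the set of generic points.

\begin{lem}\label{lem:wall}
Let $y$ be close to $z$.

\noindent
{\rm(i)} Let $X$ be a subquotient of the bimodule $B_z$ and let $N$ be a cyclic
$\U(\rg)$-module. If $Y=X\ot_{\U(\rg)}N$ is nonzero, then $Y\ne YV_z^+$.

\noindent
{\rm(ii)} The elements $a^z-a$ with $a\in\n$ belong to $\Hc_zV_z^+$. If $y$ is
generic, then so do the elements $h^z-h^y+\delta(\n)(h)$ with $h\in\ag$.

\noindent
{\rm(iii)} If $y$ is generic, then $\la$ occurs at $y$ if and only if
$B_z\ot_{\U(\rg)}M(\la)\ne0$.
\end{lem}

\begin{proof}
(i) A basis of $V_z^+$ acts on $Y$ by commuting right multiplications. The
automorphisms $\exp\ad b$ with $b\in V_z$ fix the elements \eqref{sharp}, so
they act on $Y$, and they shift these multiplications by arbitrary constants.
Apply Lemma~\ref{lem:count}(ii).

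(ii) If $a\in\n$, then $a^z-a=-q(a)$. Every monomial of $q(a)$ has positive
weight with respect to $y-z$, so its two factors commute and one of them lies in
$V_z^+$. Now let $y$ be generic. Choose weight vectors $p_k$ of weights $\al_k$
forming a basis of $V_z^+$, and vectors $p_k'$ of weights $-\al_k$ such that
$p_kp'_l-p'_lp_k=\delta_{kl}$. Then
\[
q(h)=-\tfrac12\sum_k\al_k(h)\,(p_kp_k'+p_k'p_k)\equiv-\delta(V_z^+)(h)
\mod\Hc_zV_z^+,
\]
and the claim follows from \eqref{crit}.

(iii) By (ii), the weight $\la$ occurs at $y$ exactly when $Y/YV_z^+\ne0$ for
$Y=B_z\ot M(\la)$. It remains to use (i).
\end{proof}

We call a type $(x,s,f)$ {\em principal} if $f$ is a regular nilpotent element
of $\lf$ which belongs to an $\mathfrak{sl}_2$-triple $e,2\rho,f$ of $\lf$ with
$\rho\in\ag_\RR$. Thus $[\rho,f]=-f$, and the eigenvalues of $\ad\rho$ on $\lf$
are integers. If $\lf$ is abelian, we take $f=\rho=0$.

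\begin{prop}\label{prop:zero}
A principal type occurs for our chain.
\end{prop}

\begin{proof}
{\em Step 1: some weight occurs at a generic point.} We have $B_z\ne0$ for some
$z$. Apply Lemma~\ref{lem:count}(i) successively to generators of the center of
$\U(\rg)$, passing to a kernel or a cokernel each time. This gives a nonzero
subquotient $X$ of $B_z$ with a right central character. Take a generic point
$y_0$ close to $z$, and a dominant weight $\la'$ with this central character. By
Lemmas~\ref{lem:hc}(i) and~\ref{lem:wall}(i), the $I$-module $Y/YV_z^+$ with
$Y=X\ot M(\la')$ is nonzero. By Lemma~\ref{lem:wall}(ii), each $a\in\kg_{y_0}$
acts on it as $\ad a+\ga(a)$, and each $h\in\ag$ acts as $\ad h$ plus a
constant. A common eigenvector of these operators shows that some weight $\la$
occurs at $y_0$.

{\em Step 2: special points.} Take a rational point $x\in\Ac$, so that
$\theta_x$ has finite order. The centralizer of $\ag$ in $\lf$ is a Cartan
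subalgebra of $\lf$ \cite[Lemma~8.1]{kac}. A general element of $\ag_\RR$
defines a system of simple roots of $\lf$, which is permuted by $\theta_x$.
Representatives of the orbits have linearly independent restrictions to $\ag$.
Hence we can find $v\in x+\ag_\RR$ such that $\theta_v$ fixes a sum $f$ of
nonzero root vectors for the negatives of all simple roots. The half-sum $\rho$
of the positive coroots of $\lf$ lies in $\ag_\RR$, and $f\in\Lg_{v,0}$ is a
regular nilpotent element both in $\lf$ and in $\Lg_{v,0}$. Call such a point
$v$ {\em special}. All points of $v+(Q^\vee\cap\ag)$ are special.

{\em Step 3: crossing the walls.} The Killing form is positive definite on
$\ag_\RR$, and we use it to identify $\ag$ with $\ag^*$. Consider the set of
$u\in\ag_\RR$ such that, for every nonzero weight $\al$ of $\ag$ in $\g$,
\begin{equation}\label{cone}
\al(u)\ne0,\qquad\text{and}\qquad\al(u)>0\quad\text{if}\quad
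\operatorname{Re}\,\langle\la,\al\rangle>0.
\end{equation}
This is an open cone. It is nonempty, since it contains a small perturbation of
$\operatorname{Re}\la$. Therefore we can choose $u$ in the cone so that
$v=y_0+u$ is special. The segment from $y_0$ to $v$ contains only finitely many
nongeneric points.

Let $z\ne v$ be one of them, and suppose that $\la$ occurs at $z-\ve u$ for
small $\ve>0$. Then $B_z\ne B_zZ_\la$ by Lemma~\ref{lem:wall}(iii). The positive
roots of $\Lg_{z,0}$ defined by the point $z+\ve u$ are those with $\al(u)>0$,
and $\la$ is dominant for them by \eqref{cone}. By Lemmas~\ref{lem:hc}(i)
and~\ref{lem:wall}(iii), the weight $\la$ occurs at $z+\ve u$. We conclude by
induction that $\la$ occurs at $v-\ve u$.

{\em Step 4.} The positive roots of $\Lg_{v,0}$ defined by the point $v-\ve u$
are those with $\al(u)<0$, and $\la$ is antidominant for them. By
Lemmas~\ref{lem:wall}(iii) and~\ref{lem:hc}(ii),
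\[
B_v\ot_{\U(\n')}\CC_\vartheta\ne0,
\]
where $\n'$ is the positive part of $\Lg_{v,0}$ with respect to $\rho$, and
$\vartheta=(f,\,\cdot\,)$. Apply parts (i) and (ii) of Lemma~\ref{lem:wall} with
$z=v$ and $y=v+\ve\rho$. We obtain a nonzero vector in an $I$-module on which
\[
\kg_v\oplus\n'\oplus V_v^+=\kg_{y,\ve}
\]
acts by $(\ga+f,\,\cdot\,)$. So the principal type $(y,\ve,f)$ occurs.
\end{proof}

\begin{remark}
The value of the level enters the proof of Theorem~\ref{thm:whit} only through
\eqref{crit}. At any other level the linear terms in $y-z$ do not cancel, so the
weight $\la$ would change along the segment in Step~3.
\end{remark}

\section{Whittaker vectors for Takiff algebras}
\label{sec:whit}

We will now increase the depth of a principal type and shorten the chain.

\begin{lem}\label{lem:slide}
Suppose that a principal type $(x,s,f)$ occurs. Then the following principal
types occur:

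\noindent
{\rm(i)} $(x+c\rho,s+c,f)$ for all $c\ge0$ with $s+c\le r_d$;

\noindent
{\rm(ii)} $(x+z,s,f)$ for all $z\in\ag_\RR$ which are central in $\lf$.
\end{lem}

\begin{proof}
We move along a segment in $\Ac\times\RR$. By Proposition~\ref{prop:move}(i), we
can advance slightly from any point which has been reached. So it is enough to
show that a point $(x',s')$ is reached if all preceding points are.
Proposition~\ref{prop:move}(ii) shows that a type $(x',s',f+\zeta)$ occurs. In
case (ii) the grading of $\Lg$ does not change along the segment, so $\zeta=0$.

In case (i) the element $\zeta\in\Lg_{x',-s'}$ has degrees $>-s'+\ve$ at the
point $x'-\ve\rho$. This means that its $\rho$-weights are at most $-2$. For
$j<0$ the operator $\ad f$ maps the $\rho$-weight $j$ subspace of $\lf$ onto the
subspace of weight $j-1$, compatibly with the eigenspaces of $\theta_{x'}$.
Hence $\zeta$ can be removed by successive conjugations by elements of
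$\Lg_{x',0}$ of weights $-1,-2,\dots$.
\end{proof}

\begin{prop}\label{prop:up}
If a principal type occurs for a chain with $d\ge1$, then a principal type
occurs for the chain obtained by removing $\psi_d$.
\end{prop}

\begin{proof}
Put $r=r_d$ and $\kappa=e^{-2\pi\ii r}$, and mark the objects attached to the
shorter chain with primes. By Lemma~\ref{lem:slide}(i), a principal type
$(x,r,f)$ occurs. Set $\xi=\psi_d+f$. By Lemma~\ref{lem:slide}(ii) and
restriction, the types
\begin{equation}\label{xi}
(x+z,r,\xi),\qquad z\in\ag_\RR\ \text{central in}\ \lf,
\end{equation}
occur for the shorter chain. The element $\xi$ is regular in $\lf'$. Let $\xi_1$
be its component in $\mathfrak d=[\lf',\lf']$, and let $\theta$ be the
restriction of $\theta_x$ to $\mathfrak d$. Then $\theta\xi_1=\kappa\,\xi_1$.

Choose a diagram automorphism $\theta_0$ of $\mathfrak d$ in the outer class of
$\theta$. It has finite order and fixes a principal triple $e',2\rho',f'$. Set
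\[
\theta'=\theta_0\exp(2\pi\ii\,r\ad\rho').
\]
Then $\theta'f'=\kappa f'$, and $\kappa^{-1}\theta'$ preserves the slice
$f'+\mathfrak d^{e'}$. By Kostant's theorem \cite{ko}, this slice meets each
regular orbit in exactly one point. After conjugating the triple and $\theta'$
we may assume that $\xi_1$ lies in the slice. The element
$\kappa^{-1}\theta'\xi_1$ of the slice is conjugate to
$\kappa^{-1}\theta\xi_1=\xi_1$, and hence equals $\xi_1$.

Therefore $\theta'=\theta c$, where $c$ belongs to the centralizer $J$ of
$\xi_1$ in the adjoint group of $\mathfrak d$. The group $J$ is connected and
commutative \cite{ko}, and it is normalized by $\theta$. Conjugating the triple
and $\theta'$ by $j\in J$ multiplies $c$ by $\theta^{-1}j\,\theta j^{-1}$. Since
$\theta$ acts semisimply on the Lie algebra of $J$, we can arrange in this way
that $c$ lies in the identity component of $J^\theta$.

Now $\theta$ and $\theta'$ commute. Both are diagonalizable with eigenvalues of
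absolute value one, and so the same holds for $c$. The semisimple elements of
the Lie algebra of $J$ are central in $\lf$, and those fixed by $\theta$ lie in
$\ag$. It follows that $c=\exp(2\pi\ii\ad z)$ for some $z$ as in \eqref{xi}.

At the point $x'=x+z$ we thus have $\theta_{x'}=\theta'$ on $\mathfrak d$. Hence
\[
\rho'\in\Lg'_{x',0}\qquad\text{and}\qquad f'\in\Lg'_{x',-r},
\]
while $\xi-f'$ has nonnegative $\rho'$-weights. After a conjugation
$\rho'\in\ag'_\RR$. Since $r<r_{d-1}$, Proposition~\ref{prop:move}(i) applies to
the type $(x',r,\xi)$ and shows that the principal type
$(x'+\ve\rho',r+\ve,f')$ occurs for small $\ve>0$.
\end{proof}

Let $\ell\ge1$. A nonzero vector $w$ of a smooth module will be called a
{\em Whittaker vector for} $\g_\ell$ if there is a regular nilpotent element
$f\in\g$ such that
\begin{equation}\label{whit}
X[\ell]\,w=\langle f,X\rangle\,w\qquad\text{and}\qquad X[r]\,w=0
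\quad\text{for}\quad r>\ell
\end{equation}
for all $X\in\g$.

\begin{thm}\label{thm:whit}
For any proper closed two-sided ideal $I\subset\Ut$ there is a coweight $v$ with
the following property. For all sufficiently large even $\ell$, the ideal
$\tau_v(I)$ annihilates a smooth module which contains a Whittaker vector for
$\g_\ell$.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:desc}, \ref{prop:zero} and \ref{prop:up}, a principal
type $(x,s,f)$ occurs for the chain with $d=0$. Here $\lf=\g$ and $\ag=\h$. Set
$v=x-s\rho$. Then $f\in\G_{v,0}$, and the value of $f$ is a sum of nonzero root
vectors for the negatives of the simple roots defined by $\rho$. So $v$ is a
coweight. By Lemma~\ref{lem:slide}(i), the type $(v+\ell\rho,\ell,f)$ occurs for
all $\ell\ge s$. The automorphism $\tau_{v+\ell\rho}$ takes it to the character
\eqref{whit}. If $\ell$ is even, then $\ell\rho\in Q^\vee$ and
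$\tau_{v+\ell\rho}(I)=\tau_v(I)$.
\end{proof}

\section{Primitive ideals}
\label{sec:prim}

Let $P_1,\dots,P_n$ be basic invariants in $\mathrm S(\g)$, of degrees
$m_1,\dots,m_n$. We recall the description of the center $\Zg$ of $\Ut$ from
\cite{ff} and \cite[Sec.~4.3]{f}. There are Sugawara operators $S_{i,r}\in\Zg$,
with $1\le i\le n$ and $r\in\ZZ$, such that $\Zg$ is the inverse limit of the
polynomial algebras
\[
\CC[S_{i,r}]\big/(S_{i,r}\mid r>m_i\ell),\qquad\ell\ge0.
\]
The continuous characters $\chi:\Zg\to\CC$ are identified with the opers on the
punctured disc for the Langlands dual Lie algebra. We denote by $I_\chi$ the
closure of the ideal $(\ker\chi)\,\Ut$.

The $\ell$-th of these polynomial algebras acts on the module
\[
M_\ell=\U/\U\,t^{\ell+1}\g[[t]],
\]
which is induced from the regular representation of the Takiff algebra
$\g_\ell$. The associated graded space $\gr M_\ell$ is the algebra of polynomial
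functions on the space of series $Y(t)\in t^{-\ell}\g[[t]]$, where $X[r]$ is the
function $(X[r],Y(t))$. The symbol of $S_{i,r}$ is the coefficient of $t^{-r}$
in $P_i(Y(t))$.

\begin{remark}
For $m_i\ell-\ell\le r\le m_i\ell$ the image of $S_{i,r}$ in $M_\ell$ lies in
$\U(\g_\ell)$ and is central there. For a suitable choice of the $P_i$, these
elements have the same symbols as the generators of the center of $\U(\g_\ell)$
constructed in \cite[Sec.~3]{m}.
\end{remark}

Let $\Nc\subset\g$ be the nilpotent cone. By \cite{ko}, restriction to $\Nc$
identifies the space of harmonic polynomials in $\mathrm S(\g)$ with $\CC[\Nc]$.
For $\ell\ge1$ and $H\in\mathrm S(\g)$, we write $H[\ell]\in M_\ell$ for the
result of the substitution $X\mapsto X[\ell]$. It is well defined, since the
order of the factors does not matter in $M_\ell$.

\begin{prop}\label{prop:inv}
Let $\chi$ be a continuous character of $\Zg$, and let $\ell\ge1$ be such that
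$\chi(S_{i,r})=0$ for $r>m_i\ell$. Then $M_{\ell,\chi}=M_\ell/I_\chi M_\ell$ is
nonzero. Any nonzero subspace of $M_{\ell,\chi}$ which is stable under
$\ad t\g[[t]]$ contains the image of $H[\ell]$ for some nonzero harmonic
polynomial $H$.
\end{prop}

\begin{proof}
The jet schemes of $\Nc$ are reduced irreducible complete intersections
\cite[Appendix]{mu}. So the symbols of the $S_{i,r}$ with $r\le m_i\ell$ form a
regular sequence. Hence $\gr M_{\ell,\chi}$ is the algebra of functions on the
arc space of $\Nc$, and it is an integral domain. Here the arc corresponding to
$Y(t)$ is $t^\ell Y(t)$.

Any arc in $\Nc$ with a regular initial point is conjugate to a constant arc
under the group $\exp t\g[[t]]$. Such arcs are dense, so an invariant function
on the arc space depends only on the initial point. The invariants of
$t\g[[t]]$ in $\gr M_{\ell,\chi}$ are therefore the symbols of the elements
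$H[\ell]$ with harmonic $H$. These elements are themselves annihilated by
$\ad t\g[[t]]$. By induction on the degree, their images exhaust the invariants
in $M_{\ell,\chi}$. The adjoint action of $t\g[[t]]$ is locally finite and
locally nilpotent, so each nonzero stable subspace contains a nonzero invariant.
\end{proof}

\begin{thm}\label{thm:main}
For any continuous character $\chi$ of $\Zg$, the ideal $I_\chi$ is the only
proper closed two-sided ideal of $\Ut$ which contains $\ker\chi$. In particular,
it is the annihilator of every nonzero smooth module on which $\Zg$ acts by
$\chi$.

The map $\chi\mapsto I_\chi$ is a bijection from the set of opers on the
punctured disc onto the set of primitive ideals of $\Ut$. The primitive ideals
coincide with the maximal closed two-sided ideals.
\end{thm}

\begin{proof}
The ideal $I_\chi$ is proper by Proposition~\ref{prop:inv}. Let
$I\supset I_\chi$ be a proper closed two-sided ideal. The automorphisms $\tau_v$
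preserve the center and so permute the ideals $I_\chi$. Hence we may assume that
$v=0$ in Theorem~\ref{thm:whit}. Take a large even $\ell$, so that both that
theorem and Proposition~\ref{prop:inv} apply.

The image of $I$ in $M_{\ell,\chi}$ is stable under $\ad t\g[[t]]$. If it is
nonzero, then $H[\ell]\in IM_\ell$ for some nonzero harmonic polynomial $H$. It
follows that $H[\ell]$ annihilates every Whittaker vector for $\g_\ell$ in every
$I$-module. On a vector satisfying \eqref{whit} it acts by the scalar $H(f)$.
Such a vector exists for one regular nilpotent element $f$, and hence, by
conjugation, for all of them. Thus $H$ vanishes on $\Nc$, which is impossible.
So $I$ and $I_\chi$ have the same image in $M_\ell$ for arbitrarily large
$\ell$. Since both ideals are closed, $I=I_\chi$.

An irreducible smooth module has at most countable dimension. By
Lemma~\ref{lem:count}(i) the center acts on it by a character, and this
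character is continuous because the module is smooth. So every primitive ideal
has the form $I_\chi$ and is a maximal closed ideal. Conversely, any proper
closed ideal $I$ annihilates the nonzero cyclic module $M_\ell/IM_\ell$ for
large $\ell$, and this module has an irreducible quotient. Hence $I$ is
contained in a primitive ideal. It follows that all maximal closed ideals,
including all $I_\chi$, are primitive. Finally, $I_\chi\cap\Zg=\ker\chi$, so
that the map $\chi\mapsto I_\chi$ is injective.
\end{proof}

\begin{cor}
Two irreducible smooth modules at the critical level have the same annihilator
in $\Ut$ if and only if they have the same central character. An irreducible
smooth module is annihilated by a closed two-sided ideal $I$ if and only if the
coefficient-wise reduction of $I$ at its oper $\chi$ vanishes, that is,
$I\subset I_\chi$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, the annihilator of such a module is $I_\chi$.
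\end{proof}

\begin{remark}
The analogue of Theorem~\ref{thm:main} is false at a positive integer level $k$.
There the center is trivial, while the annihilator of an integrable module
contains the coefficients of the series $e(z)^{k+1}$ for a long root vector $e$.
At the critical level the theorem determines the primitive and the maximal
closed ideals. We have not proved the stronger statement that every closed
two-sided ideal of $\Ut$ is generated by central elements.
\end{remark}

\begin{thebibliography}{99}

\bibitem{a}
T. Arakawa,
{\it W-algebras at the critical level},
Contemp. Math. {\bf 565} (2012), 1--13.

\bibitem{bg}
J. N. Bernstein and S. I. Gelfand,
{\it Tensor products of finite and infinite dimensional representations of
semisimple Lie algebras},
Compositio Math. {\bf 41} (1980), 245--285.

\bibitem{bs}
R. Biswal and S. J. Sierra,
{\it Ideals in enveloping algebras of affine Kac--Moody algebras},
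Algebra Number Theory {\bf 19} (2025).

\bibitem{dix}
J. Dixmier,
{\it Enveloping algebras},
Graduate Studies in Mathematics 11, AMS, Providence, RI, 1996.

\bibitem{d}
M. Duflo,
{\it Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante
d'une alg\`ebre de Lie semi-simple},
Ann. of Math. {\bf 105} (1977), 107--120.

\bibitem{ff}
B. Feigin and E. Frenkel,
{\it Affine Kac--Moody algebras at the critical level and Gelfand--Dikii
algebras},
Int. J. Mod. Phys. A {\bf 7}, Suppl. 1A (1992), 197--215.

\bibitem{fi}
J. Fintzen,
{\it Types for tame $p$-adic groups},
Ann. of Math. {\bf 193} (2021), 303--346.

\bibitem{f}
E. Frenkel,
{\it Langlands correspondence for loop groups},
Cambridge University Press, 2007.

\bibitem{fg}
E. Frenkel and D. Gaitsgory,
{\it $D$-modules on the affine Grassmannian and representations of affine
Kac--Moody algebras},
Duke Math. J. {\bf 125} (2004), 279--327.

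\bibitem{gi}
V. Ginzburg,
{\it Harish-Chandra bimodules for quantized Slodowy slices},
Represent. Theory {\bf 13} (2009), 236--271.

\bibitem{kac}
V. G. Kac,
{\it Infinite dimensional Lie algebras},
third edition, Cambridge University Press, 1990.

\bibitem{kim}
J.-L. Kim,
{\it Supercuspidal representations: an exhaustion theorem},
J. Amer. Math. Soc. {\bf 20} (2007), 273--320.

\bibitem{ko}
B. Kostant,
{\it Lie group representations on polynomial rings},
Amer. J. Math. {\bf 85} (1963), 327--404.

\bibitem{m}
A. I. Molev,
{\it Casimir elements and Sugawara operators for Takiff algebras},
J. Math. Phys. {\bf 62} (2021), 011701.

\bibitem{mp}
A. Moy and G. Prasad,
{\it Unrefined minimal $K$-types for $p$-adic groups},
Invent. Math. {\bf 116} (1994), 393--408.

\bibitem{mu}
M. Musta\c{t}\u{a},
{\it Jet schemes of locally complete intersection canonical singularities},
with an appendix by D. Eisenbud and E. Frenkel,
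Invent. Math. {\bf 145} (2001), 397--424.

\bibitem{pt}
T. A. Pham and H. Tan,
{\it Nonzero central quotients of the Virasoro enveloping algebra are simple},
arXiv:2611.33310.

\bibitem{rt}
M. Ra\"{\i}s and P. Tauvel,
{\it Indice et polyn\^omes invariants pour certaines alg\`ebres de Lie},
J. Reine Angew. Math. {\bf 425} (1992), 123--140.

\bibitem{ra}
S. Raskin,
{\it $\mathcal W$-algebras and Whittaker categories},
Selecta Math. (N.S.) {\bf 27} (2021), Paper No. 46.

\bibitem{ry}
S. Raskin and D. Yang,
{\it Affine Beilinson--Bernstein localization at the critical level},
Ann. of Math. {\bf 200} (2024).

\bibitem{ro}
F. Rodier,
{\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations},
Lecture Notes in Math. {\bf 466}, Springer, 1975, 151--171.

\bibitem{v}
E. B. Vinberg,
{\it The Weyl group of a graded Lie algebra},
Math. USSR-Izv. {\bf 10} (1976), 463--495.

\bibitem{yu}
J.-K. Yu,
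{\it Construction of tame supercuspidal representations},
J. Amer. Math. Soc. {\bf 14} (2001), 579--622.

\end{thebibliography}

\end{document}
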